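\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Samp}{\operatorname{Samp}}
\newcommand{\Nis}{\operatorname{Nis}}
\newcommand{\Est}{\operatorname{Est}}

\title{High-Precision and Almost-Linear-Time\\ SC Derandomization for ROBPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic small-space algorithms that approximate, to error $\varepsilon$, the transition matrix of a read-once branching program (ROBP) of length $n$ and width $w$. Put $\Lambda=\log(2+\log_{nw}(1/\varepsilon))$. Over a constant alphabet, our results for arbitrary ROBPs are as follows.
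\begin{itemize}
\item Space $O(\log n+\Lambda\log w)$ suffices for all $n$, $w$ and $\varepsilon$.
\item For every $\delta>0$, time $n^{1+\delta}w^{O(\Lambda)}$ and space $O(\log n+\log^2w+\Lambda\log w)$ suffice simultaneously. For error $1/\poly(nw)$, this is an SC derandomization in time $n^{1+\delta}\poly(w)$.
\end{itemize}
The first result builds on OpenAI's recent proof of $\mathrm L=\mathrm{BPL}$, from which the known error reductions give space $O(\Lambda\log(nw))$. Replacing our term $\Lambda\log w$ by $o(\Lambda\log w)$ would improve Savitch's theorem. The second result does not use $\mathrm L=\mathrm{BPL}$, and neither do the next two, which concern regular ROBPs.
\begin{itemize}
\item The space bound $O(\log^2n+\log(w/\varepsilon))$ of Cheng and Wu (2026) can be attained, for each entry, in time $\poly(n,1/\varepsilon,\log w)$ in place of $\poly(n,1/\varepsilon,w)$.
\item Reachability, and even the acceptance probability to relative error $2^{-w}$, can be computed in space $O(\log n+\log^2w)$. For $w=2^{O(\sqrt{\log n})}$ this is logarithmic, whereas the algorithm of Cheng and Wu uses space $O(\log^{3/2}n)$.
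\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

On a fixed input, a probabilistic logspace machine is a layered Markov chain, and derandomizing it amounts to approximating a product of stochastic matrices. Nisan \cite{Nis94} did this in polynomial time and polylogarithmic space simultaneously, which places BPL in the class SC. Saks and Zhou \cite{SZ99} lowered the space at the cost of superpolynomial time. The usual model for the problem is the following.

\begin{definition}[ROBPs]
A read-once branching program of length $n$ and width $w$ over an alphabet $\Sigma$ is a sequence of $n$ layers, each a map $[w]\times\Sigma\to[w]$. On input $z\in\Sigma^n$, layer $i$ updates the current state using the symbol $z_i$. The program accepts if it moves from a given start state into a given accepting set. It is \emph{regular} if every state has exactly $|\Sigma|$ preimages under every layer. It is a \emph{permutation ROBP} if every symbol permutes the states in every layer.
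\end{definition}

The transition matrix $W_{0..n}$ records the probability of moving from each initial state to each final state on a uniform input. Several works approximate it with a better dependence on $n$ or on $w$. We quote their bounds for a constant alphabet. At error $1/\poly(nw)$, Ahmadinejad et al.\ \cite{AKM20} use space $O(\log(nw)\log\log(nw))$ for regular ROBPs. Cohen, Doron, Sberlo and Ta-Shma \cite{CDST23}, and Putterman and Pyne \cite{PP23}, use space $\widetilde O(\log n+\sqrt{\log n}\log w)$ for arbitrary ROBPs.

The work closest to ours is that of Cheng and Wu \cite{CW26b}, who give polynomial-time algorithms for regular ROBPs. Their main theorem reaches error $1/\poly(nw)$ in space $O(\log^2n+\log w)$. They also reach error $1/\poly(w)$ in space $O(\log n\log w)$, and in space $O(\log n)$ when $w=O(\log n)$. For $w\le2^{O(\sqrt{\log n})}$ they decide reachability, that is, whether any input is accepted, in space $O(\log^{3/2}n)$.

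Shortly afterwards, a preprint of OpenAI \cite{Ope26} proved $\mathrm L=\mathrm{BPL}$. It reaches error $1/\poly(nw)$ in space $O(\log(nw))$ for every ROBP. This leaves two questions. The first is how far the error can be lowered. Define
\[
\Lambda:=\log\left(2+\frac{\log(1/\varepsilon)}{\log(nw)}\right),
\]
so that $O(\Lambda)$ squarings take the error from $1/(nw)$ to $\varepsilon$. Combining \cite{Ope26} with the error reduction of \cite{AKM20,CDST23,PP23} gives space $O(\Lambda\log(nw))$, and exact multiplication takes space $O(\log n\log w)$. These are the best bounds we know of, and neither improves the reachability algorithm of \cite{CW26b}. The second question is the running time, which both \cite{CW26b} and \cite{Ope26} bound only by a polynomial in $nw$.

\subsection{Our Results}

Matrix errors are measured in the induced $1$-norm unless stated otherwise, and $0<\varepsilon\le1/2$.

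\paragraph{Derandomization with arbitrarily small error.}
Our first result is that each squaring of the error costs $O(\log w)$ bits, however long the program is.

\begin{theorem}[Space for arbitrary error]\label{thm:space}
Given an ROBP of length $n$ and width $w$ over $\Sigma$, a deterministic algorithm computes $\widehat W$ with $\|\widehat W-W_{0..n}\|_1\le\varepsilon$ in space
\[
O(\log|\Sigma|+\log n+\Lambda\log w)
\]
and time $\poly(n,|\Sigma|)\,w^{O(\Lambda)}$.
\end{theorem}

Since $w^\Lambda\le w/\varepsilon$, the time is always $\poly(n,w,|\Sigma|,1/\varepsilon)$. The space is logarithmic whenever $\log(1/\varepsilon)\le n^{O(1/\log w)}\log(nw)$. Thus every width $w=n^{o(1)}$ admits superpolynomially small error in logspace. For example, at $w=2^{\sqrt{\log n}}$ and $\varepsilon=2^{-w}$ we use space $O(\log n)$, while both earlier bounds are $\Theta(\log^{3/2}n)$. \Cref{thm:space} is the only result of this paper that relies on \cite{Ope26}.

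\paragraph{SC derandomization of long-narrow ROBPs in almost-linear time.}
With an additional $O(\log^2w)$ bits, the time becomes almost linear in the length.

\begin{theorem}[Almost-linear time]\label{thm:time}
Fix $\delta>0$. The approximation in \Cref{thm:space} can be computed deterministically in time $n^{1+\delta}w^{O(\Lambda)}\poly(|\Sigma|)$ and, simultaneously, space
\[
O(\log|\Sigma|+\log n+\log^2w+\Lambda\log w).
\]
The hidden constants depend only on $\delta$.
\end{theorem}

For $\varepsilon=1/\poly(nw)$ and a constant alphabet, this is time $n^{1+\delta}\poly(w)$ and space $O(\log n+\log^2w)$. Compared with the bound $O(\log n\log w)$ of \cite{CW26b} for $w\le n$, it has smaller error, uses no more space, and needs no regularity. For $w=2^{o(\sqrt{\log n})}$ and $\varepsilon=2^{-w}/\poly(n)$, it gives logarithmic space together with time $n^{1+\delta+o(1)}$.

\paragraph{SC derandomization of short-wide regular ROBPs.}
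In the opposite regime, we keep the space bound of Cheng and Wu and make the time polylogarithmic in the width. The program is given by queries. A query names a layer and a state, and returns the images and the preimages of that state.

\begin{theorem}[Time polylogarithmic in the width]\label{thm:wide}
Given query access to a regular ROBP and a start state $s$, a deterministic algorithm lists the nonzero entries of a vector $\widehat p$ with $\|\widehat p-W_{0..n}e_s\|_\infty\le\varepsilon$. It runs in time $\poly(n,|\Sigma|,1/\varepsilon,\log w)$ and space
\[
O(\log|\Sigma|+\log^2n+\log(1/\varepsilon)+\log w).
\]
\end{theorem}

Running this algorithm from every start state, with $\varepsilon=1/\poly(nw)$, recovers the main theorem of \cite{CW26b}. For permutation ROBPs, time polylogarithmic in $w$ also follows by enumerating the seeds of the generators in \cite{HPV21,CW26a}. At $\varepsilon=1/n$, however, the better of these has $n^{O(\sqrt{\log n})}$ seeds.

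\paragraph{Reachability in regular ROBPs.}
For regular programs, a small enough additive error is a relative error.

\begin{theorem}[Relative error and reachability]\label{thm:reach}
Fix $\delta>0$. Given a regular ROBP, a deterministic algorithm computes every entry of $W_{0..n}$ to within a factor $1\pm\varepsilon$. It runs in time $n^{1+\delta}w^{O(\log w+\log\log(1/\varepsilon))}\poly(|\Sigma|)$ and space
\[
O\bigl(\log|\Sigma|+\log n+\log^2w+\log w\log\log(1/\varepsilon)\bigr).
\]
In particular, reachability in regular ROBPs is decidable in space $O(\log|\Sigma|+\log n+\log^2w)$.
\end{theorem}

Cheng and Wu obtain logarithmic space for binary programs of polylogarithmic width. \Cref{thm:reach} obtains it for every alphabet, throughout their range $w\le2^{O(\sqrt{\log n})}$. The bound $O(\log n+\log^2w)$ was previously known for powers of a single matrix \cite{CDST23}.

\paragraph{Limits of these results.}
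For $w\ge n^{\Omega(1)}$, \Cref{thm:space} coincides with the earlier bound $O(\Lambda\log(nw))$. By \Cref{prop:barrier}, replacing its term $\Lambda\log w$ by $o(\Lambda\log w)$ would improve Savitch's theorem \cite{Sav70}. So would a logspace reachability algorithm for width $2^{\omega(\sqrt{\log n})}$. These are reductions, and we prove no unconditional lower bound. We also leave open whether the term $\log^2w$ can be removed from \Cref{thm:time}, or the term $\log^2n$ from \Cref{thm:wide}, at the stated running times.

\subsection{Technical Overview}

\paragraph{Error reduction along a tree.}
The basic idea is easiest to see for reachability. After the relabeling of \cite{CW26b}, a path may wait at its current state, and it needs fewer than $w$ moves. Guessing the time of the middle move costs $\log n$ bits at each of $\log w$ recursion levels. Instead, we cut the program into $w$ blocks. We guess only the block that contains the middle move, together with the states at its two ends. This costs $O(\log w)$ bits. Each of the three resulting subproblems either has half as many moves or lies inside a single block. The recursion therefore has depth $O(\log w+\log_wn)$ and uses space $O(\log^2w+\log n)$.

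Newton's iteration for inverting the Laplacian of the program has the same shape. It is the error-squaring form of the Richardson iteration of \cite{AKM20}, and a related halving recursion appears in \cite{CL24}. Applied to the whole program, each step sums over $n$ positions. We apply it at every node of a tree of arity $m=\poly(w)$, so that each step sums over $m$ positions. Every recursive call then either halves the number of correct digits or descends in the tree. This yields an arithmetic formula of size $\poly(n)w^{O(\Lambda)}$, which we evaluate by the method of Ben-Or and Cleve \cite{BC92}.

\paragraph{Almost-linear time.}
Take $m$ to be a large power of $w\log n$. A descent multiplies the number of calls by about $m$, but it divides the length by $m$. Only halving steps are expensive, and there are few of them. The difficulty lies in the initial approximations, since sampling to error $1/\poly(n)$ takes too many walks. We therefore let the precision vary through the recursion, an idea also used in \cite{CDST23}. We sample only when the required error is as large as $1/\poly(m)$. The sampled walks step through blocks many levels further down, so their number is small compared with the reduction in length.

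The walks come from generators shared by all nodes. These are built by alternating a generator with a sampler, as in \cite{CW26b}, and their seeds are fixed by search, as in \cite{Nis94}. A search for one seed that works at all nodes would be too slow. We find instead a short list of generators of which a majority works at each node, and we take medians.

\paragraph{Short-wide regular programs.}
In a regular program, discarding the states of probability below $\varepsilon/n$ changes each entry of the final distribution by at most $\varepsilon$. Truncation of this kind appears in \cite{ST13}, and a related width reduction for regular programs appears in \cite{BHPP22}. We cannot store the surviving states. However, the advice computed by the algorithm of \cite{CW26b} describes a list of paths that visits all of them. We extend this description by one layer at a time, and prune it in each round to keep it short.

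\section{Preliminaries}

Logarithms have base two. Input programs have $n,w,|\Sigma|\ge2$, and $\varepsilon$ is a power of two given by its exponent. Algorithms are Turing machines with random access to the input and a write-only output. When one algorithm reads the output of another, each requested bit is recomputed.

Let $[W_i]_{v,u}$ be the fraction of symbols on which layer $i$ sends $u$ to $v$. For an interval $S=(a,b]$, put $W_S=W_{a..b}=W_b\cdots W_{a+1}$. We write $\|\cdot\|$ for the induced $1$-norm, which is the largest absolute column sum. An \emph{$\varepsilon$-approximation} of a matrix is a matrix within distance $\varepsilon$ of it. If all factors have norm at most one, then
\begin{equation}\label{eq:hybrid}
\|A_c\cdots A_1-A'_c\cdots A'_1\|\le\sum_i\|A_i-A'_i\|.
\end{equation}
To \emph{round} a matrix to $b$ digits is to clip its entries to $[0,1]$ and truncate them after $b$ binary places. This increases its distance from any stochastic matrix by at most $w2^{-b}$. A generator $G$ \emph{$\eta$-fools} an ROBP if, for all states $u,v$, the probability over the seed $y$ that $G(y)$ leads from $u$ to $v$ is within $\eta$ of the corresponding probability for a uniform input.

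\begin{definition}[Blocks and segments]
Given an arity $m\ge2$, put $h=\max\{1,\lceil\log_mn\rceil\}$ and pad the program with identity layers to length $N=m^h\le nm$. For $0\le\ell\le h$, an \emph{$\ell$-block} is an interval $(im^\ell,(i+1)m^\ell]\subseteq(0,N]$. A \emph{$0$-segment} is a $0$-block. For $\ell\ge1$, an \emph{$\ell$-segment} is a nonempty union of consecutive $(\ell-1)$-blocks inside one $\ell$-block. We call $\ell$ the \emph{height} of the segment and regard it as part of the segment's description. In particular, every $\ell$-block is an $\ell$-segment.
\end{definition}

We use the following known results.

\begin{lemma}[{Acceptance-probability approximation \cite[Section 1]{Ope26}}]\label{lem:openai}
Fix a probabilistic machine running in polynomial time and logarithmic space. Given $(x,1^q)$, a deterministic algorithm outputs a dyadic number within $2^{-q}$ of the machine's acceptance probability on $x$, using space $O(\log(|x|+2)+q)$.
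\end{lemma}

\begin{lemma}[Nisan's generator \cite{Nis92}]\label{lem:nisan}
For $q\ge2$, there is a generator $\Nis:\{0,1\}^d\to(\{0,1\}^p)^q$ that $\alpha$-fools every ROBP of length $q$ and width at most $M$ over $\{0,1\}^p$. It has $d=O(\log q\cdot(p+\log(qM/\alpha)))$ and is computable in space $O(d)$.
\end{lemma}

\begin{lemma}[{Averaging samplers \cite{Gol11,CL20}; see \cite[Section 2]{CW26b}}]\label{lem:sampler}
For all $d$ and $0<\alpha,\gamma<1/2$, there is a map $\Samp:\{0,1\}^a\times\{0,1\}^p\to\{0,1\}^d$ such that every $f:\{0,1\}^d\to[0,1]$ satisfies
\[
\Pr_x\bigl[\,|\E_yf(\Samp(x,y))-\E_zf(z)|>\alpha\,\bigr]\le\gamma.
\]
The offline seed $x$ has length $a=d+O(\log(1/\alpha\gamma))$, and the online seed $y$ has length $p=O(\log(1/\alpha)+\log\log(1/\gamma))$. The map is computable in space $O(d+\log(1/\alpha\gamma))$. We call it an $(\alpha,\gamma)$-sampler.
\end{lemma}

The next lemma combines \cite{BC92} with Chinese remaindering. Its proof is in \Cref{app:formula}.

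\begin{lemma}[Formula evaluation]\label{lem:formula}
Let $a,q\ge2$. Consider a tree of depth at most $d$ whose leaves hold integer multiples of $1/q$ in $[0,1]$. Each internal node has at most $3a$ children, grouped into triples, and computes a signed sum of the products of these triples. Put $L=\lceil3^d\log(aq)\rceil$.

The value at the root can be computed to $L$ binary places in space $O(d\log a+\log q)$, plus the space needed to read the label of a node from its address. The algorithm makes $\poly(L)$ traversals of the tree. Each traversal evaluates a node of depth $i$ at most $4^i$ times. Apart from reading labels, the algorithm spends time $\poly(L)$ per evaluation.
\end{lemma}

\section{Error reduction along a tree}

The main technical lemma of this section lifts inverse-polynomial error to arbitrary error. We use it for both \Cref{thm:space} and \Cref{thm:time}.

\begin{lemma}[Error reduction]\label{lem:reduction}
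Suppose that an algorithm $\mathcal A$, given an ROBP of any length $n'$ and an integer $E\ge\max\{n',2\}$, computes a $(1/E)$-approximation of its transition matrix in space $\mathsf S(E)$ and time $n'\,\mathsf T(E)$. Here $\mathsf S$ and $\mathsf T$ may also depend on $w$ and $|\Sigma|$. Let $\kappa\ge1$ be an integer. Then an $\varepsilon$-approximation of $W_{0..n}$ can be computed in space
\[
O\bigl(\mathsf S(E)+\log(n|\Sigma|)+\kappa\Lambda\log w\bigr)
\]
and time $n^{1+O(1/\kappa)}w^{O(\kappa\Lambda)}\,\mathsf T(E)\poly(|\Sigma|,\log n)$, for some $E\le2(nw^{2\kappa})^4$. The hidden constants do not depend on $\kappa$.
\end{lemma}

\begin{proof}[Proof of \Cref{thm:space}]
Consider the probabilistic logspace machine that receives an ROBP, states $u,v$, and $1^E$, and accepts if a random walk from $u$ ends at $v$. It draws each symbol from $O(\log(Ew|\Sigma|))$ fair bits, with total variation error at most $1/(2wE^2)$. Since the length is at most $E$, its acceptance probability is within $1/(2wE)$ of the $(v,u)$ entry of the transition matrix. Apply \Cref{lem:openai} with $q=\lceil\log(2wE)\rceil$ to every entry. This gives an algorithm $\mathcal A$ with $\mathsf S(E)=O(\log(Ew|\Sigma|))$.

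\Cref{lem:reduction} with $\kappa=1$ now gives the space bound. The time bound follows by counting configurations.
\end{proof}

\subsection{One Newton step}

Let $S$ be an $\ell$-segment with $\ell\ge1$. It consists of $c\le m$ blocks of height $\ell-1$, with transition matrices $A_1,\dots,A_c$. Put $U_i=A_i\cdots A_1$ and $V_i=A_c\cdots A_{i+1}$. For $0<i<c$, these are the matrices of a prefix and a suffix of $S$, both of which are $\ell$-segments. Given approximations of all these matrices, with $\widetilde U_0=\widetilde V_c=I$, define
\begin{equation}\label{eq:newton}
X:=\sum_{i=1}^{c}\widetilde V_i\widetilde A_i\widetilde U_{i-1}-\sum_{i=1}^{c-1}\widetilde V_i\widetilde U_i.
\end{equation}
Each entry of $X$ is a signed sum of at most $2mw^2$ products of three numbers, where the constants $0$ and $1$ are allowed as factors.

\begin{lemma}\label{lem:newton}
Suppose that the prefixes and suffixes are approximated to error $\alpha\le1$, and the blocks to error $\beta$. Then $\|X-W_S\|\le2m\alpha^2+4m\beta$.
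\end{lemma}

\begin{proof}
Replacing every $\widetilde A_i$ by $A_i$ changes $X$ by at most $c(1+\alpha)^2\beta\le4m\beta$. Put $\Delta_i=\widetilde U_i-U_i$ and $\Gamma_i=\widetilde V_i-V_i$. Then
\begin{align*}
\widetilde V_iA_i\widetilde U_{i-1}&=W_S+\Gamma_iU_i+V_{i-1}\Delta_{i-1}+\Gamma_iA_i\Delta_{i-1},\\
\widetilde V_i\widetilde U_i&=W_S+\Gamma_iU_i+V_i\Delta_i+\Gamma_i\Delta_i.
\end{align*}
Sum the first line over $1\le i\le c$ and subtract the sum of the second over $1\le i<c$. Since $\Delta_0=\Gamma_c=0$, the linear terms cancel. What remains is $W_S$ together with fewer than $2m$ terms of norm at most $\alpha^2$.
\end{proof}

\subsection{Proof of \texorpdfstring{\Cref{lem:reduction}}{the error reduction lemma}}

\begin{proof}
Use arity $m=2^{\kappa\lceil\log w\rceil}$, so that $w^\kappa\le m\le w^{2\kappa}$, and put $E=2N^4$. Let $J\ge0$ be the least integer with $N^{-2^J}\le\varepsilon/2$. Since $N^2\ge nw$, we have $J=O(\Lambda)$.

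\paragraph{The recursion.}
For each $\ell$-segment $S$ and each $j\ge0$, define a matrix $X_S^j$ of \emph{order} $j$ as follows.
\begin{enumerate}
\item If $\ell=0$, then $X_S^j=W_S$.
\item If $\ell\ge1$ and $j=0$, run $\mathcal A$ on the subprogram on $S$ and round its output to $\lceil\log(Ew)\rceil$ digits.
\item Otherwise apply \eqref{eq:newton}, using order $j-1$ for the prefixes and suffixes and order $j$ for the blocks.
\end{enumerate}

\paragraph{Error analysis.}
Let $e(j,\ell)$ be the largest value of $\|X_S^j-W_S\|$ over $\ell$-segments, and put $e_j=\max_\ell e(j,\ell)$. We show by induction that $N^3e_j\le N^{-2^j}$. The base case holds because $e_0\le2/E=N^{-4}$. For $j\ge1$, we have $e(j,0)=0$, and \Cref{lem:newton} gives
\[
e(j,\ell)\le2m\,e_{j-1}^2+4m\,e(j,\ell-1).
\]
Hence
\[
e_j\le2m\,e_{j-1}^2\sum_{i<h}(4m)^i\le(4m)^he_{j-1}^2\le N^3e_{j-1}^2.
\]
Thus $N^3e_j\le(N^3e_{j-1})^2$, which completes the induction. We output $X^J_{(0,N]}$ rounded to $\lceil\log(2w/\varepsilon)\rceil$ digits. Its error is at most $\varepsilon$.

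\paragraph{Space and time analysis.}
Expand one entry of $X^J_{(0,N]}$ using rule 3. Each expansion lowers $j+\ell$ by one. We obtain a tree as in \Cref{lem:formula}, with
\[
d=J+h,\qquad a=2mw^2,\qquad q=|\Sigma|\,2^{\lceil\log(Ew)\rceil}.
\]
Its parameter $L$ is at least $2^{J+1}\log N+1$, which covers the required digits. The address of a node determines its segment, order and matrix position, using $O(\log N+\log d)$ bits of scratch space. Only one call to $\mathcal A$ is active at any time. Since $d\log a=O(\log n+\kappa\Lambda\log w)$, the space bound follows.

One traversal makes at most $(12a)^i=(24mw^2)^i$ evaluations at depth $i$. A leaf of depth $i$ that calls $\mathcal A$ has a segment of height $d-i$, so the call takes time at most $m^{d-i}\mathsf T(E)$. The total time is therefore at most
\[
m^d\,w^{O(d)}\,\mathsf T(E)\poly(|\Sigma|,L).
\]
Here $m^d=Nm^J\le nw^{O(\kappa\Lambda)}$, $w^d\le N^{1/\kappa}w^J$, and $L=O(3^d\log(N|\Sigma|))$. Substituting these estimates gives the time bound.
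\end{proof}

\section{Derandomization of long-narrow ROBPs in almost-linear time}

By \Cref{lem:reduction}, it is enough to treat inverse-polynomial error. In this section, hidden constants are absolute unless they carry a subscript.

\begin{lemma}[Inverse-polynomial error]\label{lem:base}
Fix an integer $\kappa\ge8$. Given an ROBP of length $n\ge1$ and an integer $E\ge\max\{n,2\}$, a deterministic algorithm computes a $(1/E)$-approximation of $W_{0..n}$ in time $n\,E^{O(1/\kappa)}\poly_\kappa(w,|\Sigma|)$ and space $O_\kappa(\log(E|\Sigma|)+\log^2w)$.
\end{lemma}

\begin{proof}[Proof of \Cref{thm:time}]
Use the algorithm of \Cref{lem:base} as $\mathcal A$ in \Cref{lem:reduction}, with the same $\kappa$ in both. We have $\log E=O_\kappa(\log(nw))$ and $E^{O(1/\kappa)}\le n^{O(1/\kappa)}w^{O(1)}$. So the space is as claimed, and the time is $n^{1+O(1/\kappa)}w^{O_\kappa(\Lambda)}\poly_\kappa(|\Sigma|)$. Choose $\kappa$ large enough in terms of $\delta$.
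\end{proof}

The proof of \Cref{lem:base} needs two tools.

\subsection{Generators shared by many programs}

\begin{lemma}[Shared generators]\label{lem:shared}
Let $M=2^L$ with $L\ge1$, let $r$ be an integer with $8L\le r\le M$, and let $1/M\le\eta<1$. Let $\{Q_\iota\}_{\iota\in\mathcal J}$ be a nonempty family of ROBPs of length $M$ and width at most $M$ over $\{0,1\}^L$. Let $t$ be the least odd integer greater than $4\log|\mathcal J|/r$.

A deterministic algorithm finds advice of $O(t(r+L^2))$ bits describing generators $G_1,\dots,G_t$ with seed length $O(\log(r/\eta))$, such that each $Q_\iota$ is $\eta$-fooled by more than half of them. The algorithm uses space $O(t(r+L^2))$, makes $\poly(t)2^{O(r)}$ queries to each $Q_\iota$, and spends further time $|\mathcal J|\poly(t)2^{O(r)}$. From the advice alone, any output symbol of a generator can be computed in space $O(r+\log t)$ and time $\poly(t)2^{O(r)}$.
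\end{lemma}

\begin{proof}
Put
\[
q=2^{\min\{L,\lfloor r/L\rfloor\}},\qquad K=\lceil L/\log q\rceil,\qquad\alpha=M^{-5},\qquad\gamma=2^{-r}M^{-4}.
\]
Then $K\le L$, $K\le1+2L^2/r$, and $M\le q^K\le M^2$. Pad the programs with identity layers to length $q^K$.

\paragraph{One generator.}
Choose $p=O(L)$ with $p\ge L$, large enough to be the online seed length of an $(\alpha,\gamma)$-sampler. This is possible because $r\le M$. Let $\Nis$ be the generator of \Cref{lem:nisan} for the parameters $p,q,M,\alpha$. Its seed length is $O(L\log q)=O(r)$. Let $\Samp$ be an $(\alpha,\gamma)$-sampler into its seed space, and let $\Samp'$ be an $(\eta/2,\gamma)$-sampler into $\{0,1\}^p$.

A generator is described by offline seeds $x_1,\dots,x_{K+1}$ of $O(r)$ bits each. Let $H_0(y)$ be the first $L$ bits of $y\in\{0,1\}^p$. For $1\le i\le K$, define by concatenation
\[
\widehat H_i(z)=H_{i-1}(\Nis(z)_1)\cdots H_{i-1}(\Nis(z)_q),\qquad H_i(y)=\widehat H_i(\Samp(x_i,y)).
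\]
The generator is $G(y)=H_K(\Samp'(x_{K+1},y))$, restricted to its first $M$ symbols. It has the stated seed length. One output symbol is computed by following a single branch of the recursion, in space $O(r)$.

\paragraph{Error analysis.}
Fix a program $Q$ in the family. For $i\le K$, cut $Q$ into intervals of length $q^i$. Say that $x_i$ \emph{fails} for $Q$ if, on one of these intervals, some transition probability under $H_i$ differs from that under $\widehat H_i$ by more than $\alpha$. Say that $x_{K+1}$ fails if some transition probability of $Q$ under $G$ differs from that under $H_K$ by more than $\eta/2$. Each condition involves at most $M^4$ tests. So, whatever the earlier seeds are, a random $x_i$ fails with probability at most $2^{-r}$. Failure can be decided by enumeration, in space $O(r)$ and with $2^{O(r)}$ steps and queries.

Suppose that no seed fails for $Q$. Let $e_i$ be the largest $1$-norm error of $H_i$ on the intervals of length $q^i$. Then $e_0=0$, and \eqref{eq:hybrid} and \Cref{lem:nisan} give $e_i\le qe_{i-1}+2M\alpha$. Hence $e_K\le2M\alpha q^K\le2M^{-2}\le\eta/2$, and $G$ $\eta$-fools $Q$.

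\paragraph{Fixing the seeds.}
We fix the $t(K+1)$ seeds of $t$ such generators in order, by the method of conditional expectations. Let $f_\iota$ count the seeds fixed so far that fail for $Q_\iota$, and put $\Phi=\sum_\iota2^{rf_\iota}$. A random next seed multiplies $\Phi$ by at most $1+2^{-r}2^r=2$ in expectation. We choose the seed that minimizes $\Phi$. At the end, $2^{rf_\iota}\le|\mathcal J|2^{t(K+1)}$ for every $\iota$. Since $K+1\le2L\le r/4$,
\[
f_\iota\le\frac{\log|\mathcal J|}{r}+\frac{t(K+1)}{r}<\frac t2.
\]
Thus more than half of the generators have no seed that fails for $Q_\iota$.

The advice has $O(t(K+1)r)=O(t(r+L^2))$ bits. For each of the $2^{O(r)}$ candidates for a seed, we recompute the counts $f_\iota$ one at a time and accumulate $\Phi$, which has $O(tr)$ bits. This gives the stated resource bounds.
\end{proof}

\subsection{Walks on approximate matrices}

We now fix the parameters for \Cref{lem:base}. Put $\mu=\kappa w\lceil\log E\rceil$, and let the arity $m$ be the least power of two with $m\ge\mu^\kappa$. Put
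\[
g=\kappa^2,\qquad M=m^{2g},\qquad\zeta=1/M,\qquad\eta=m^{-\kappa-1},\qquad r=\max\{8\log M,\lceil(\log E)/\kappa\rceil\}.
\]
These satisfy $m\ge8w^2$ and $r\le m^2\le M$.

Let $S$ be an $\ell$-segment with $\ell\ge1$. Its \emph{pieces} are the blocks of height $\ell'=\max\{\ell-g,0\}$ that it contains. There are at most $m^{\ell-\ell'}\le m^g$ pieces. Let $A^S$ be the sequence of their exact transition matrices.

The algorithm knows only approximations of $A^S$, and these depend on the advice. We need a notion of a good generator that is independent of the approximations. Saks and Zhou \cite{SZ99} remove a similar dependence by random shifts. Here we leave a margin around each sampling threshold.

\begin{definition}[Threshold program]
Let $A=(A_1,\dots,A_c)$ be nonnegative $w\times w$ matrices with $c\le M$, and let $\rho\ge0$. The program $Q(A,\rho)$ has states $[w]\cup\{\bot\}$ and alphabet $\{0,\zeta,\dots,1-\zeta\}$, identified with $\{0,1\}^{\log M}$. Its layer $i$ sends $u\in[w]$ to $v\in[w]$ on the symbols $z$ with
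\[
\sum_{v'<v}[A_i]_{v',u}+\rho\ \le\ z\ <\ \sum_{v'\le v}[A_i]_{v',u}-\rho.
\]
All other transitions lead to $\bot$. The program is padded with identity layers to length $M$.
\end{definition}

Call a generator $G$ \emph{good for $S$} if, for all $u,v\in[w]$, its output leads from $u$ to $v$ in $Q(A^S,\zeta)$ with probability at least $[W_S]_{v,u}-2\eta$.

\begin{lemma}\label{lem:margin}
Let $\widetilde A$ be any sequence of nonnegative $\zeta$-approximations of the matrices in $A^S$.
\begin{enumerate}
\item If $G$ $\eta$-fools $Q(\widetilde A,2\zeta)$, then $G$ is good for $S$.
\item If $G$ is good for $S$, then for all $u,v\in[w]$, its output leads from $u$ to $v$ in $Q(\widetilde A,0)$ with probability within $2w\eta$ of $[W_S]_{v,u}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Corresponding partial column sums of $\widetilde A$ and $A^S$ differ by at most $\zeta$. Hence, in the list
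\[
Q(A^S,3\zeta),\qquad Q(\widetilde A,2\zeta),\qquad Q(A^S,\zeta),\qquad Q(\widetilde A,0),
\]
an input that leads from $u$ to $v\in[w]$ in one program does so in all later ones.

A half-open subinterval of $[0,1)$ of length $\lambda$ contains a fraction $\lambda\pm\zeta$ of the alphabet. So layer $i$ of $Q(A^S,3\zeta)$ moves from $u$ to $v$ with probability between $[A_i^S]_{v,u}-7\zeta$ and $[A_i^S]_{v,u}$. By \eqref{eq:hybrid}, a uniform input leads from $u$ to $v$ in that program with probability at least
\[
[W_S]_{v,u}-7w\zeta m^g\ge[W_S]_{v,u}-\eta.
\]
The same bound holds in the second program of the list. Replacing the uniform input by the output of $G$ loses at most $\eta$, and passing to the third program proves the first claim.

For the second claim, fix $u$. By goodness, the probability of ending at $v$ in the fourth program is at least $[W_S]_{v,u}-2\eta$, for each $v$. These $w$ probabilities sum to at most $1=\sum_v[W_S]_{v,u}$. So none of them exceeds $[W_S]_{v,u}+2w\eta$.
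\end{proof}

\subsection{Proof of \texorpdfstring{\Cref{lem:base}}{the main lemma}}

\begin{proof}
There are at most $Nm^{2-\ell}$ segments of height $\ell\ge1$, and hence at most $2Em^2$ segments of positive height. We apply \Cref{lem:shared} only to families indexed by such segments. Every advice string therefore describes $t=O(\kappa)$ generators with $m^{O(\kappa)}$ seeds each. Call an advice string \emph{$\ell$-good} if, for each segment of height between $1$ and $\ell$, more than half of its generators are good for that segment.

\paragraph{The recursion.}
Given advice, an $\ell$-segment $S$, and an integer $k\ge1$, we define a matrix $\Est(S,k)$. It is obtained by rounding the following matrix to $(k+2)\log m$ digits.
\begin{enumerate}
\item If $\ell=0$, take $W_S$.
\item If $\ell\ge1$ and $k>\kappa$, take \eqref{eq:newton}. Use $\Est(\cdot,\lceil k/2\rceil+1)$ for the prefixes and suffixes, and $\Est(\cdot,k+2)$ for the blocks. We call these \emph{halving calls} and \emph{descending calls}, respectively.
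\item If $\ell\ge1$ and $k\le\kappa$, let $\widetilde A^S$ consist of the matrices $\Est(\cdot,2g)$ of the pieces of $S$. We call these \emph{sampling calls}. For each generator $G_i$, compute the fraction of seeds whose output leads from $u$ to $v$ in $Q(\widetilde A^S,0)$. Take the median of these $t$ fractions as the $(v,u)$ entry.
\end{enumerate}
Every call lowers $(\ell,k)$ lexicographically, so the recursion terminates.

\paragraph{Error analysis.}
We claim that, with $\ell$-good advice, every segment $S$ of height at most $\ell$ satisfies
\begin{equation}\label{eq:est}
\|\Est(S,k)-W_S\|\le m^{-k}.
\end{equation}
We use induction along the recursion. Rounding costs at most $wm^{-k-2}\le m^{-k-1}$, which settles rule 1. Under rule 2, \Cref{lem:newton} bounds the error before rounding by $2m\cdot m^{-k-2}+4m\cdot m^{-k-2}$. The total is at most $7m^{-k-1}\le m^{-k}$. Under rule 3, the matrices $\widetilde A^S$ are nonnegative $\zeta$-approximations. By \Cref{lem:margin}, more than half of the fractions are within $2w\eta$ of $[W_S]_{v,u}$, and so is their median. The total error is at most $2w^2\eta+m^{-k-1}\le m^{-k}$.

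\paragraph{Finding the advice.}
We use $h$ rounds. At the start of round $\ell$, we hold $(\ell-1)$-good advice; none is needed when $\ell=1$. Apply \Cref{lem:shared} to the programs $Q(\widetilde A^S,2\zeta)$, where $S$ ranges over the segments of heights $1,\dots,\ell$ and $\widetilde A^S$ is computed with the current advice. All pieces have height less than $\ell$. So \eqref{eq:est} and \Cref{lem:margin} show that the new advice is $\ell$-good. Goodness refers only to exact matrices, and we may erase the old advice.

After round $h$, we output $\Est((0,N],k_0)$, where $k_0=\lceil\log_mE\rceil$. By \eqref{eq:est}, its error is at most $1/E$. Note that $h\le k_0$ and $m^{k_0}\le Em$.

\paragraph{Depth of the recursion.}
Every outermost call has $k\le k_0+2g$. Consider a chain of nested calls below it. The chain has at most $h$ descending calls and at most $h/g+1$ sampling calls. A descending call multiplies $k$ by at most $1+2/\kappa$, a sampling call multiplies it by at most $2g$, and a halving call multiplies it by at most $3/4$. Since $k$ is always at least one, the number $H$ of halving calls satisfies
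\[
(4/3)^H\le(k_0+2g)(1+2/\kappa)^h(2g)^{h/g+1}.
\]
Using $g=\kappa^2$ and $\log k_0\le k_0/\kappa+\log\kappa$, we obtain
\begin{equation}\label{eq:halving}
H=O(k_0/\kappa+\kappa).
\end{equation}
In particular, the chain has length $O(k_0+\kappa)$. Also, $k\le3k_0+2g$ throughout the chain. So all entries have at most $b$ binary places, where $b=O(\log E+\kappa^2\log m)=\mu^{O(1)}$.

\paragraph{Computing one digit.}
From now on, a call returns a single digit of a single entry. Under rule 1, this takes counting and long division.

Under rule 2, the entry before rounding has the form $\sum_{j=0}^{3b}\sigma_j2^{-j}$. Each $\sigma_j$ is a signed sum of at most $2mw^2(b+1)^2$ products of three digits. We compute $\sigma_{3b},\dots,\sigma_0$ in this order and propagate a signed carry. We keep only the requested digit and the integer part, and the latter decides the clipping. This makes $m\mu^{O(1)}$ calls and stores $O(\log m)$ bits.

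Under rule 3, we run through the generators and their seeds. At each piece, we read the column of the current state and accumulate its partial sums. This makes $m^{\ell-\ell'}m^{O(\kappa)}$ calls. During a call we store the seed, the current symbol and state, a partial sum, and $O(\kappa)$ counters. These take $O_\kappa(\log m)$ bits. The $O(r)$ bits used to produce a symbol are released before the next call.

\paragraph{Space analysis.}
A call names its segment relative to the segment of its caller. Absolute positions are recomputed from the stack when the input is read. Each stack frame thus has $O_\kappa(\log m)$ bits, and the stack has $O_\kappa(\log E+\log m)$ bits. The two advice strings and the search in \Cref{lem:shared} use $O_\kappa(r+\log^2M)=O_\kappa(\log E+\log^2m)$ bits. Rule 1 adds $O(\log(Em|\Sigma|))$ bits. Since $\log^2m=O_\kappa(\log^2w+\log E)$, the space bound follows.

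\paragraph{Time analysis.}
Fix an outermost call of height $\ell$ and a sequence of call types. We count the chains below this call that have the given types. Each descending call contributes a factor $m\mu^{O(1)}$ and lowers the height by one. Each sampling call that lowers the height by $j$ contributes $m^{j+O(\kappa)}$. Each halving call contributes $m\mu^{O(1)}$. By \eqref{eq:halving} and $\mu\le m^{1/\kappa}$, the count is at most
\[
m^\ell\cdot m^H\cdot\mu^{O(k_0+\kappa)}\cdot m^{O(\kappa)(h/g+1)}\le m^\ell\,m^{O(k_0/\kappa+\kappa)}\le m^\ell E^{O(1/\kappa)}m^{O(\kappa)}.
\]
Summing over the $2^{O(k_0+\kappa)}$ sequences of types preserves this bound.

Let $R$ denote any factor of the form $E^{O(1/\kappa)}m^{O(\kappa^2)}\poly(|\Sigma|)$. Since $2^{O(r)}\le R$, each call does at most $R$ work outside its subcalls. One digit at height $\ell$ therefore takes time $m^\ell R$.

In each round of the search, the program of an $\ell$-segment receives at most $R$ queries, each of which takes time $m^\ell R$. There are at most $Nm^{2-\ell}$ such segments, $h$ heights, and $h$ rounds, where $h\le\mu$. Hence the search takes time $NR$, and so does the final output. Finally, $N\le nm$ and
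\[
m^{O(\kappa^2)}=\mu^{O(\kappa^3)}\le E^{1/\kappa}\poly_\kappa(w),
\]
which gives the time bound.
\end{proof}

\section{Derandomization of short-wide regular ROBPs}

We prove \Cref{thm:wide} by running the algorithm of Cheng and Wu on programs whose width does not depend on $w$. We use their result in the following form.

\begin{lemma}[{\cite[Section 5]{CW26b}}]\label{lem:cw}
Given a permutation ROBP of length $n$ and width $w$, and $\eta>0$, a deterministic algorithm approximates every entry of $W_{0..n}$ to within $\eta$. It runs in time $\poly(n,w,|\Sigma|,1/\eta)$ and space $O(\log^2n+\log(w|\Sigma|/\eta))$.

The algorithm also stores an advice string $x$. From $x$ and the parameters alone, one can print a list $Z_x\subseteq\Sigma^n$ within the same time and space bounds. Whenever $[W_{0..n}]_{v,u}>\eta$, some string in $Z_x$ leads from $u$ to $v$.
\end{lemma}

The first paragraph is their low-error lemma for permutation ROBPs. The second is read off from its proof. There, $x$ is the offline seed of their generator $\mathcal G_x$. Together with $x$, each term of their signed expansion and each seed of their weighted generator specify one input string. These strings form $Z_x$. The output matrix is a linear combination of the permutation matrices of these strings. An entry greater than $\eta$ has a nonzero estimate, so some string realizes it.

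\begin{proof}[Proof of \Cref{thm:wide}]
We first apply the conversion of \cite[Appendix A]{CW26b}. It gives a permutation ROBP on $[w]\times\Sigma$ whose first coordinate follows the original random walk. A transition of the new program depends only on one edge of the old program and on the rank of that edge among the edges with the same endpoint. So it can be computed from two queries. Approximating the new program to error $\varepsilon/|\Sigma|$ and summing over the second coordinate gives the required vector. We may therefore assume that the input $B$ is a permutation ROBP.

\paragraph{Heavy states.}
A \emph{corridor} is a sequence $C=(C_0,\dots,C_n)$ of sets of states with $C_0=\{s\}$. Put $p_0^C=e_s$, and obtain $p_i^C$ from $W_ip_{i-1}^C$ by setting the entries outside $C_i$ to zero. The vector $p_i^C$ is monotone in $C_1,\dots,C_i$ and is at most $W_{0..i}e_s$ entrywise.

Put $\theta=\varepsilon/(2n)$. Define a corridor $H$ inductively by $H_i=\{v:(W_ip_{i-1}^H)_v\ge\theta\}$. The rows of $W_i$ sum to one, so $W_i$ does not increase the $\infty$-norm. Each truncation changes an entry by less than $\theta$. Hence
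\begin{equation}\label{eq:heavy}
\|W_{0..n}e_s-p_n^H\|_\infty\le n\theta=\varepsilon/2.
\end{equation}
Call $C$ \emph{$j$-complete} if $H_i\subseteq C_i$ for all $i\le j$. In that case $p_i^C(v)\ge p_i^H(v)\ge\theta$ for all $i\le j$ and $v\in H_i$.

\paragraph{Restricting the program to a corridor.}
Suppose that every $C_i$ has at most $K$ states, and number the states of $C_i$ in increasing order. For each symbol, the edges of $B$ from $C_{i-1}$ to $C_i$ define a partial injection on $[K]$. Extend it to a permutation by matching the unused sources and targets in order. Add a counter modulo $n+1$ that is incremented on every new edge. For each $i\in\{0,\dots,n\}$, take a copy of this program in which the layers after the $i$th are identities. Let $B^C$ be the disjoint union of these copies.

Then $B^C$ is a permutation ROBP of width $K(n+1)^2$. Let $v\in C_i$. In copy $i$, a string leads from $s$ to $v$, with counter zero at both ends, exactly when its first $i$ symbols lead $B$ from $s$ to $v$ inside $C$. In particular, $p_i^C(v)$ is an entry of the transition matrix of $B^C$.

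\paragraph{The algorithm.}
Start with the $0$-complete corridor $(\{s\},\varnothing,\dots,\varnothing)$. Given a $j$-complete corridor $C$ with $j<n$, perform the following round.
\begin{enumerate}
\item Apply \Cref{lem:cw} to $B^C$ with error $\theta/4$. Let $D_i$ consist of the states $v\in C_i$ for which the estimate of $p_i^C(v)$ is at least $\theta/2$. Then $|D_i|\le4/\theta$ for all $i$, and $H_i\subseteq D_i$ for $i\le j$.
\item Put $F_0=\{s\}$, and let $F_i$ be the set of images of $D_{i-1}$ under layer $i$. Every state of $H_i$ has a preimage in $H_{i-1}$, so $F$ is $(j+1)$-complete. Also, $|F_i|\le4|\Sigma|/\theta$.
\item Apply \Cref{lem:cw} to $B^F$ with error $\theta/4$, and store the advice $x$ and the parameters. Let $C'_i$ be the set of states that $B$ reaches from $s$ on the length-$i$ prefixes of the strings in $Z_x$.
\end{enumerate}
For $i\le j+1$ and $v\in H_i$, we have $p_i^F(v)\ge\theta$, so $v\in C'_i$ by \Cref{lem:cw}. Thus $C'$ is $(j+1)$-complete. It can be listed from the new advice by queries to $B$, and we erase the advice that described $C$.

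After $n$ rounds, we hold an $n$-complete corridor $C$. We output the estimates of $p_n^C$ from step 1. Since $p_n^H\le p_n^C\le W_{0..n}e_s$, inequality \eqref{eq:heavy} bounds the error by $\varepsilon/2+\theta/4\le\varepsilon$.

\paragraph{Space and time analysis.}
The bound on $|F_i|$ does not depend on $C$. So in every round, the advice has $O(\log^2n+\log(|\Sigma|/\varepsilon))$ bits, and all lists have size bounded by one fixed polynomial in $n$, $|\Sigma|$ and $1/\varepsilon$. A round composes a constant number of algorithms. Each of them applies \Cref{lem:cw} to a program of this size, prints $Z_x$, or processes lists of states by queries and comparisons. A state has a name of $\lceil\log w\rceil$ bits. Each of these algorithms therefore meets the time and space bounds of the theorem, and so does their composition. Only the advice and its parameters pass from one round to the next.
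\end{proof}

\section{Reachability in regular ROBPs}

The following bound is standard. A similar argument on the growth of the reachable set underlies the hitting set of Braverman, Rao, Raz and Yehudayoff \cite{BRRY14}.

\begin{lemma}\label{lem:minprob}
In a regular ROBP, every nonzero entry of $W_{0..n}$ is at least $|\Sigma|^{-(w-1)}$.
\end{lemma}

\begin{proof}
Fix a start state $u$. Let $R_i$ be the support of $W_{0..i}e_u$, and let $\lambda_i$ be its least positive entry. Always $\lambda_i\ge\lambda_{i-1}/|\Sigma|$. The $|\Sigma||R_{i-1}|$ edges leaving $R_{i-1}$ all enter $R_i$, so regularity gives $|R_i|\ge|R_{i-1}|$. If equality holds, then every edge entering $R_i$ comes from $R_{i-1}$. Each positive entry is then an average of earlier positive entries, and $\lambda_i\ge\lambda_{i-1}$. The support can grow at most $w-1$ times.
\end{proof}

\begin{proof}[Proof of \Cref{thm:reach}]
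Put $\tau=2^{-w\lceil\log|\Sigma|\rceil}$. Apply \Cref{thm:time} with error $\varepsilon\tau/4$, and replace every estimate below $\tau/2$ by zero. By \Cref{lem:minprob}, this sets exactly the zero entries to zero, and the other entries have relative error at most $\varepsilon$. For this choice of error,
\[
\Lambda=O\bigl(\log w+\log\log(2|\Sigma|)+\log\log(1/\varepsilon)\bigr).
\]
The time and space bounds follow, because $\log w\log\log(2|\Sigma|)=O(\log^2w+\log|\Sigma|)$.
\end{proof}

Finally, we record the reduction behind the limits stated in the introduction. It is a bounded-distance version of the NL-hardness observed in \cite{CW26b}.

\begin{proposition}\label{prop:barrier}
Let $G$ be a directed graph on $V=2^b$ vertices, let $s,t$ be vertices, and let $1\le k<V$. In space $O(\log V)$, one can construct a binary permutation ROBP of width $V^3$ and length $kb$ with the following property. It accepts with probability at least $V^{-k}$ if $G$ has a path from $s$ to $t$ with at most $k$ edges, and with probability zero otherwise.
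\end{proposition}

\begin{proof}
Add a loop at every vertex. The states are the triples $(u,a,c)\in\{0,1\}^b\times\{0,1\}^b\times\mathbb Z_V$. The program has $k$ rounds of $b$ layers each. Layer $i$ of a round adds its input bit to $a_i$ modulo two. The last layer of the round then increments $c$ if $(u,a)$ is not an edge, and swaps $u$ with $a$. All these maps are permutations.

Start at $(s,0,0)$. The values of $u$ after the $k$ rounds are independent and uniform, and $c$ counts the non-edges along the resulting sequence. Accept if $u=t$ and $c=0$. The acceptance probability is $V^{-k}$ times the number of walks of length $k$ from $s$ to $t$.
\end{proof}

Consequently, for $w=V^3$, $k<V$ and $n\ge k\log V$, an approximation with error $w^{-k}$ decides distance-$k$ reachability on $V$ vertices. \Cref{thm:space} computes this approximation in space $O(\log n+\log V\log(2k))$. The second term is Savitch's bound for that problem, which is the best we know of. Taking $k=V-1$ and $n=kb$ gives $\Lambda=\Theta(\log V)$. A bound of $O(\log(nw))+o(\Lambda\log w)$ would therefore solve directed reachability in space $o(\log^2V)$.

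Similarly, suppose that reachability in regular ROBPs were in logspace for some constructible width bound $2^{\omega(\sqrt{\log n})}$. Padding the program above to a suitable length $2^{o(\log^2V)}$ would again give space $o(\log^2V)$. An SC algorithm for such a width would solve directed reachability in polylogarithmic space and time $V^{o(\log V)}$, which to our knowledge is also open.

\appendix
\section{Evaluating formulas in small space}\label{app:formula}

\begin{proof}[Proof of \Cref{lem:formula}]
We first evaluate the tree modulo a prime $p$ that does not divide $q$. Following \cite{BC92}, we use three registers $R_1,R_2,R_3\in\mathbb F_p$. For a node with value $f$, distinct indices $i,j$, and either sign, we construct a routine that performs $R_i\gets R_i\pm fR_j$ and restores the other registers.

At a leaf, this is done directly. For a signed sum, we run the routines of its terms in turn. For a product $fg$, let $k$ be the third index and perform
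\[
R_i\gets R_i\mp fR_k,\qquad R_k\gets R_k+gR_j,\qquad R_i\gets R_i\pm fR_k,\qquad R_k\gets R_k-gR_j.
\]
The net effect is $R_i\gets R_i\pm fgR_j$. Nesting this construction twice handles a product of three children, and calls each of them at most four times. A pending routine stores $O(\log a)$ bits. Starting from $(R_1,R_2,R_3)=(0,1,0)$, one traversal thus leaves the root value modulo $p$ in $R_1$, using space $O(d\log a+\log p+\log q)$.

By induction, a node whose subtree has depth at most $i$ has a value in $q^{-3^i}\mathbb Z$ of absolute value at most $a^{(3^i-1)/2}$. So if $f$ is the root value, then $Z=q^{3^d}f+2^L$ is an integer in $[0,2^{L+1}]$. It is determined by its residues modulo the first $L+2$ primes that do not divide $q$. At most $\log q\le L$ primes divide $q$, so the primes we use have $O(\log L)$ bits.

Conversion from such residues to binary, integer powering with a unary exponent, and integer division are all computable in logspace \cite{CDL01,HAB02}. Hence $\lfloor2^Lf\rfloor$ can be computed from the residues in space $O(\log L)$ and time $\poly(L)$. We answer each request for a residue by a new traversal. Since $\log L=O(d+\log\log(aq))$, the stated bounds follow.
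\end{proof}

\end{document}
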